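\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bD}{\mathbf D}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\bz}{\mathbf z}
\newcommand{\se}{\mathsf e}
\newcommand{\OB}{\mathcal O\mathbb B}
\newcommand{\Kato}{\mathrm{Kato}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Symb}{Symb}
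\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\per}{per}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\begin{document}

\title[Kato's Euler system and modular symbols]{Kato's Euler system and overconvergent modular symbols in every slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hecke translates of an overconvergent modular symbol give the Fourier coefficients of a rigid analytic modular form, whose de Rham class is a dual exponential of Kato's zeta element at a twist beyond the critical range. This applies to all primes $p$ and all newforms of weight at least two, including those which are supercuspidal at $p$. At odd primes not dividing the level it yields a canonical normalization of Bella\"iche's critical-slope $p$-adic $L$-function, and shows that the normalized function is exactly Kato's. This answers a question of Lei, Loeffler and Zerbes, who proved the equality for CM forms up to two unknown scalars.
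\end{abstract}

\maketitle

\section{Setup}

\subsection{Introduction}

Let $g$ be a cuspidal newform of weight $k\ge 2$ and level $N$. If $p\nmid N$, each root $\beta$ of the Hecke polynomial at $p$ gives rise to two $p$-adic $L$-functions. One is the Mellin transform of an overconvergent eigensymbol \cite{PS,Bel}. The other is the image of Kato's zeta element under Perrin-Riou's regulator. For $v_p(\beta)<k-1$ they are determined by their interpolation property, and so are equal \cite[Theorem 16.6]{Kato}. For $v_p(\beta)=k-1$ their equality was raised as a problem in \cite[Remark 9.7]{PS}.

Lei, Loeffler and Zerbes proved it for CM forms, up to an unknown scalar for each sign, and asked for normalizations making it exact \cite[Theorem 3.4 and Note 3.5]{LLZ}. Hansen \cite{Han} treated forms whose Galois representation is indecomposable at $p$; see also \cite{Wang,BB1}. In the remaining, \emph{$\theta$-critical}, case, which contains the CM forms, the eigensymbol specializes to zero, so it cannot be normalized by its classical specialization. Benois and B\"uy\"ukboduk \cite{BB2} compare the constructions in this case, assuming that the eigencurve has ramification index $2$, with normalizations depending on auxiliary choices on the eigencurve. In infinite slope there is no distinguished eigensymbol, although Kato's element still defines a $p$-adic $L$-function \cite{RJ}. Zhou \cite{Zhou} and Colmez--Wang \cite{CW} have related Kato's element to completed cohomology by means of the $p$-adic local Langlands correspondence.

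In this paper we replace the eigensymbol by an \emph{arbitrary} overconvergent lift $\Phi$ of a classical cuspidal symbol $\gamma$, subject only to a condition which removes Eisenstein series. We show that the generating series of the $L$-values of the symbols $\Phi|T_m$, at any integer $\ge k+2$, is a modular form on a wide open subspace of the modular curve. Its de Rham class is independent of the lift, and is the corresponding dual exponential of Kato's element $\bz_\gamma$ (Theorem \ref{thm:reciprocity}). There is no hypothesis on $p$, on the slope or on the residual representation, and the formula determines these dual exponentials for every newform (Corollary \ref{cor:all}). For odd $p\nmid N$ it gives an identity
\[ L_p^{\Kato}(\gamma)=\sum_{m\ge1}L_p(\Phi|T_m)\,q^m \pmod{\theta^{k-1}M^\dagger_{2-k}}\]
for Kato's vector-valued $p$-adic $L$-function (Theorem \ref{thm:vector}). From this we extract a canonical eigensymbol, whose $p$-adic $L$-function is equal to Kato's with no scalar or Euler factor intervening (Theorem \ref{thm:main}). Neither complex multiplication nor a bound on the ramification index is assumed.

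The proof rests on the fact that a twist which is too large to be critical in weight $k$ is critical in all large weights, and these approach $k$ $p$-adically. Wang \cite{Wang} interpolated Kato's reciprocity law over weight space on $q$-expansions; our task is to show that the limit converges on a large region and to identify its de Rham class. For this we integrate powers of a period of the universal elliptic curve, an idea taken from \cite{AIS,AI}. The passage from Manin symbols to zeta elements follows \cite[\S13]{Kato} (see also \cite{Nak}), and the use of Bernoulli polynomials in Lemma \ref{lem:extend} is modelled on \cite{KZ}. The $p$-adic Beilinson formula of \cite{BD} is an analogue for the Bloch--Kato logarithm at good primes.

\subsection{Notation}

Let $p$ be any prime. Fix an isomorphism $\CC\cong\Qpb$, and let $\zeta=(e^{2\pi i/p^n})_n$, a basis of $\Zp(1)$. We identify $\Gamma=\Gal(\QQ(\mu_{p^\infty})/\QQ)$ with $\Zp^\times$ by the cyclotomic character $\chi$, and put $\sigma_b=\chi^{-1}(b)$. We write $\cH(\Gamma)$ for the algebra of distributions on $\Gamma$, and $H^1_{\Iw}$ for the global Iwasawa cohomology of \cite[\S12.2]{Kato}. Coefficients lie in $\Qp$, and are extended without comment when necessary. Throughout, $\kappa=k-2$.

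Let $M\ge5$ be divisible by $p$. Let $Y=Y_1(M)$ classify pairs $(E,P)$ with $P$ of order $M$, and let $X$ be its compactification. We uniformize $Y(\CC)=\Gamma_1(M)\backslash\mathfrak H$ by
\[ \tau\longmapsto\big(\CC/(M\tau\ZZ+\ZZ),\ \tau\big)=(\CC^\times/q^{M\ZZ},\ q),\qquad q=e^{2\pi i\tau}.\]
A modular form of weight $k$ is a section of $\omega^\kappa\otimes\Omega^1(\log)$, and its expansion $\sum a_mq^m$ is taken with respect to $\omega_{\can}^\kappa\,dq/q$. Our uniformization differs from Kato's by the Atkin--Lehner involution. Thus his operator $T'(m)$, which we call $T_m$ (or $U_m$ if $m\mid M$), acts on expansions by the usual formula.

Let $\TT$ be the relative Tate module of the universal curve $\pi:E\to Y$. Let $\cE$ be its de Rham realization, with $\Fil^{-1}\cE=\cE$, $\Fil^0\cE=\omega$ and $\Fil^1\cE=0$. Put
\[ V_k=H^1(Y_{\overline\QQ},\Sym^\kappa R^1\pi_*\Qp),\qquad D_k=H^1_{\log\dR}(X_{\Qp},\Sym^\kappa\cE).\]
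We identify $V_k$ with Betti cohomology, and $D_{\dR}(V_k(i))$ with $D_k$ for all $i$. The comparison isomorphism is the usual one, induced by the Poincar\'e lemma for the sheaf $\OB=\OB_{\dR}$ (\cite{Sch}, \cite[Theorem 1.1]{DLLZ}; cf.~\cite[\S11]{Kato}). We write $\per$ for the complex period map, $\iota$ for complex conjugation on $V_k$, and $\gamma^\pm=\frac12(1\pm\iota)\gamma$.

Fix a prime $\ell_0\equiv1\bmod M$, and in each weight $k$ put
\[ \se=T_{\ell_0}-1-\ell_0^{k-1}.\]
This operator kills the Eisenstein series of level $M$ and is invertible on cusp forms. So its image $V_k^0$ is the cuspidal part of $V_k$, and is identified with its image on compactly supported cohomology.

\subsection{Modular symbols}

Let $\cD_\kappa\to\bD_\kappa\to\bL_\kappa$ be the duals of the locally analytic functions on $\Zp$, of $\Qp\langle z\rangle$, and of the polynomials of degree $\le\kappa$. Integral matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of nonzero determinant with $p\nmid a$ and $p\mid c$ act on them on the right, dually to
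\[\phi(z)\longmapsto(a+cz)^\kappa\phi\Big(\frac{b+dz}{a+cz}\Big).\]
We write $\Symb$ for modular symbols of level $\Gamma_1(M)$, and $\Phi\{\alpha,\alpha'\}$ for the value of $\Phi$ on $(\alpha')-(\alpha)$. For $\Phi\in\Symb(\cD_\kappa)$, let $L_p(\Phi)\in\cH(\Gamma)$ be the restriction of $\Phi\{\infty,0\}$ to $\Zp^\times$.

Let $\varepsilon_1,\varepsilon_2$ be the basis $M\tau,1$ of $\TT$. Then $P=\varepsilon_1/M$, so the coset $\TT_P=\varepsilon_1+M\TT$ is intrinsic to $(E,P)$. The map $z\mapsto\varepsilon_1+Mz\varepsilon_2$ identifies $\cD_\kappa$ with the dual of the locally analytic functions on $\TT_P$ which are homogeneous of degree $\kappa$ under $1+M\Zp$. It identifies $\bL_\kappa$ with $\Sym^\kappa\TT\otimes\Qp$. In this way $V_k^0=\Symb(\bL_\kappa)|\se$, and for a cusp form $F$ we have
\begin{equation}\label{eq:per}
\begin{aligned}
\per(F)\{\alpha,\alpha'\}(\phi)&=(2\pi i)^{k-1}\int_\alpha^{\alpha'} F(\tau)\phi(-\tau)\,d\tau,\\
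(\iota\gamma)\{\alpha,\alpha'\}(\phi)&=(-1)^\kappa\,\gamma\{-\alpha,-\alpha'\}(\phi(-z)).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:lift}
Every $\gamma\in V_k^0$ is the image of an element of $\Symb(\cD_\kappa)|\se$.
\end{lemma}

\begin{proof}
By Poincar\'e duality, $\Symb(-)=H_1(\Gamma_1(M),-)$. The map $\Zp[[\TT_P]]\to\bL_\kappa$ factors through $\cD_\kappa$. Let $J$ be its kernel and $L$ its image, which is a lattice. The obstruction to lifting a class in $H_1(\Gamma_1(M),L)$ lies in $H_0(\Gamma_1(M),J)$. As $J$ is compact, this is $H_0(G,J)$, where $G$ is the closure of $\Gamma_1(M)$ in $\mathrm{SL}_2(\Zp)$. So the obstruction factors through $H_1(G,L)$, which is finite by Lazard's theorem and Whitehead's lemma. Hence $\Symb(\cD_\kappa)\to\Symb(\bL_\kappa)$ is surjective, and we apply $\se$.
\end{proof}

\begin{definition}
Let $j\ge0$, and let $\eta$ be a Dirichlet character modulo $p^n$, with $n\ge1$. Define $c_\alpha$, for $\alpha\in(Mp^n)^{-1}\ZZ/\ZZ$, by requiring $\sum_\alpha c_\alpha e^{2\pi im\alpha}$ to be $\eta(m)$ if $(m,M)=1$ and $0$ otherwise. For $\Phi\in\Symb(\bD_\kappa)$, put
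\[ \lambda_{\eta,j}(\Phi)=\frac1{j!}\sum_\alpha c_\alpha\,\Phi\{\infty,\alpha\}\big((z+\alpha)^j\big),\qquad
\Theta_{\eta,j}(\Phi)=\sum_{m\ge1}\lambda_{\eta,j}(\Phi|T_m)\,q^m.\]
\end{definition}

For $j\le\kappa$ these depend only on the classical specialization of $\Phi$. Expanding the operators $U_\ell$ gives
\begin{equation}\label{eq:trivial}
j!\,\lambda_{1,j}(\Phi)=\Big(\Phi\,\Big|\prod_{\ell\mid M}(1-\ell^{-j-1}U_\ell)\Big)\{\infty,0\}(z^j).
\end{equation}
Similarly, for $\eta$ primitive, $\lambda_{\eta,j}(\Phi)$ is an elementary multiple of $L_p(\Phi|U_p^n)(\eta^{-1}\chi^j)$ with the Euler factors at the other primes of $M$ removed.

\subsection{A wide open subspace}

Let $X^\mu\subset X^{\an}$ be the affinoid on which $E$ has ordinary or multiplicative reduction and the $p$-part of $P$ lies in the formal group. Put $W=X^{\an}\setminus X^\mu$. In the Katz--Mazur model \cite[Chapter 13]{KM}, $W$ is the tube of the union of all but one of the components of the special fibre. These meet at the supersingular points and the model is normal, so $W$ is connected. It is an increasing union of connected affinoids, and contains the cusp $\infty$. Put
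\[ H_k(W)=H^1_{\log\dR}(W,\Sym^\kappa\cE).\]
A modular form $F$ of weight $k$ on $W$ has a class $[F]\in H_k(W)$. The Hecke operators act on these forms and on $H_k(W)$.

\begin{lemma}\label{lem:injective}
The restriction map $D_k\to H_k(W)$ is injective on the kernel of $U_p$.
\end{lemma}

\begin{proof}
The kernel of restriction is the image of the relative de Rham cohomology $H^1(X,W)$. This is finite-dimensional, since $D_k$ and $H^0(W)$ are. It therefore suffices to show that $U_p$ is injective on $H^1(X,W)$, for then it is bijective there and on the image.

Write $U_p=\pi_{1*}\pi_2^*$, where $X'$ classifies $p$-isogenies $(E',P')\to(E,P)$, and $\pi_1$, $\pi_2$ give the target and the source. The map $\pi_2^*:H^1(X,W)\to H^1(X',\pi_2^{-1}W)$ is injective, as one sees by taking the trace. If $(E',P')\in X^\mu$ then $(E,P)\in X^\mu$. Conversely, if $(E,P)\in X^\mu$ then $E'=E/\mu_p$ and $E'\to E$ is an isomorphism on formal groups, so exactly one choice of $P'$ gives a point of $X^\mu$. Thus $\pi_1$ is \'etale along $\pi_2^{-1}X^\mu$ and maps it isomorphically to $X^\mu$. It is therefore an isomorphism on strict neighbourhoods, and $\pi_{1*}:H^1(X',\pi_2^{-1}W)\to H^1(X,W)$ is an isomorphism by excision.
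\end{proof}

\section{Reciprocity beyond the critical range}

\subsection{Zeta elements}

Let $K=\Qp(\mu_{p^n})$. For a class $y\in H^1(K,V_k(k-1-j))$, put
\[ Z_{\eta,j}(y)=\sum_{b\in(\ZZ/p^n)^\times}\eta(b)\,\sigma_b\exp^*(y)\ \in\ D_k\otimes\Qpb.\]
For $y\in H^1_{\Iw}(V_k)$, we define $Z_{\eta,j}(y)$ using the image of $y\otimes\zeta^{\otimes(k-1-j)}$ over $K$.

\begin{theorem}[{\cite[Theorems 12.4, 12.5 and 13.5]{Kato}}]\label{thm:kato}
Let $g$ be a cuspidal newform of weight $k\ge2$, let $f=\bar g$, and let $V(f)$ be the representation of \cite[\S6.3]{Kato}. Then $H^1_{\Iw}(V(f))$ is free of rank one over the Iwasawa algebra with $p$ inverted. There is a linear map $\gamma\mapsto\bz^{\Kato}_\gamma$ from $V(f)$ to $H^1_{\Iw}(V(f))$ such that, for $0\le j\le\kappa$,
\[ \per\big(Z_{\eta,j}(\bz^{\Kato}_\gamma)\big)^\pm=(2\pi i)^{\kappa-j}L_{\{p\}}(g,\eta,j+1)\,\gamma^\pm,\qquad \pm=(-1)^{\kappa-j}\eta(-1).\]
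For $j=\kappa$ the $L$-value is nonzero for all but finitely many $\eta$.
\end{theorem}

The degeneracy maps decompose $V_k^0$ as a sum of copies of such $V(f)$, in all realizations. On each copy put
\[\bz_\gamma=\prod_{\ell\mid M,\ \ell\ne p}P_\ell(g,\ell^{-k}\sigma_\ell^{-1})\cdot\bz_\gamma^{\Kato},\]
where $P_\ell(g,\ell^{-s})^{-1}$ is the Euler factor of $g$ at $\ell$. This defines a Hecke-equivariant map $V_k^0\to H^1_{\Iw}(V_k^0)$. Let $\Lambda(\eta,s)$ be the analytic continuation of $\sum_{(m,M)=1}\eta(m)m^{-s}T_m$. Then for $0\le j\le\kappa$,
\begin{equation}\label{eq:kato}
\per\big(Z_{\eta,j}(\bz_\gamma)\big)^\pm=(2\pi i)^{\kappa-j}\,\gamma^\pm|\Lambda(\eta,j+1).
\end{equation}

\begin{proposition}\label{prop:critical}
For $\gamma\in V_k^0$ and $0\le j\le\kappa$, the cusp form $Z_{\eta,j}(\bz_\gamma)$ has expansion $\Theta_{\eta,j}(\gamma)$.
\end{proposition}

\begin{proof}
By Eichler--Shimura, $F\mapsto\per(F)^\pm$ is a bijection from cusp forms to $V_k^{0,\pm}\otimes\CC$. Choose $F$ with $\per(F)^\pm=\gamma^\pm$. Then \eqref{eq:kato} gives $Z_{\eta,j}(\bz_\gamma)=(2\pi i)^{\kappa-j}F|\Lambda(\eta,j+1)$.

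Since $c_{-\alpha}=\eta(-1)c_\alpha$, the second formula of \eqref{eq:per} gives $\lambda_{\eta,j}\circ\iota=\pm\lambda_{\eta,j}$. So $\lambda_{\eta,j}(\gamma|T_m)=\lambda_{\eta,j}(\per(F|T_m))$. By the first formula of \eqref{eq:per} and the Mellin transform, this equals $(2\pi i)^{\kappa-j}a_1\big(F|T_m\Lambda(\eta,j+1)\big)$, which is $a_m(Z_{\eta,j}(\bz_\gamma))$.
\end{proof}

\subsection{Manin symbols with distribution coefficients}

For the rest of this section fix $\eta$ and $j\ge k+1$. We let $\kappa'=k'-2$ denote a variable weight, and put $\kappa_i=\kappa+2(p-1)p^i$, for $i$ so large that $\kappa_i>j$.

For $w\in(\ZZ/M)^2$ of order $M$, let $\cP_w$ be the set of $(u,v)\in\Zp^2$ congruent to $w$ modulo $M\Zp$. Let $\cP$ be the disjoint union of the $\cP_w$. On each $\cP_w$ one of the coordinates is a unit, and by fixing its value we obtain a disc representing $\cP_w/(1+M\Zp)$. For $h\ge v_p(M)$, let $A_h$ be the Banach space of functions on the union of these discs which are analytic on all closed discs of radius $p^{-h}$. For every $\kappa'$ we may regard $A_h$ as a space of functions on $\cP$, homogeneous of degree $\kappa'$ under $1+M\Zp$.

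Let $I_w$ be the path
\[y\longmapsto\big(\CC/(iy\ZZ+\ZZ),\ (w_1iy+w_2)/M\big),\qquad 0<y<\infty.\]
Along it $\TT$ has the basis $(e_1,e_2)=(iy,1)$, and $(u,v)\mapsto ue_1+ve_2$ identifies $\cP_w$ with $\TT_P$. So $\mu\in A_h^*$ defines a Borel--Moore cycle $\sum_wI_w\otimes\mu|_{\cP_w}$, and hence a class
\[ \delta_{\kappa'}(\mu)\in H^1(Y(\CC),\bD_{\kappa'}).\]
We use the same notation for its image in $V_{k'}$.

If $\mu$ is a locally analytic distribution, the class is defined in $H^1(Y(\CC),\cD_{\kappa'})$. The $I_w$ are the edges of the Farey triangulation, so every class in this group is obtained in this way. Put $\rho(u,v)=(v-u,-u)$, acting also on $w$. The boundaries of the triangles give Manin's relation
\begin{equation}\label{eq:manin}
\delta_{\kappa'}\big(\mu\circ(1+\rho+\rho^2)\big)=0.
\end{equation}

Let $c>1$ be an integer prime to $6$ with $c\equiv1\bmod Mp^n$. On $A_h$, viewed in degree $\kappa'$, define
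\[ R_{\kappa'}=\big(c^2-c^{j+1}[c^{-1},1]\big)\big(c^2-c^{j+1}[1,c^{-1}]\big),\qquad([s,s']\phi)(u,v)=\phi(su,s'v).\]

\begin{lemma}\label{lem:extend}
For $\kappa'\ne j-1$, the functional $\lambda_{\eta,j}$ is induced by a functional on $H^1(Y(\CC),\bD_{\kappa'})$, which factors through $V_{k'}$ if $\kappa'>j$. For $\mu\in A_h^*$ and $T=\se\langle d\rangle T_m$, we have
\[ \lim_{i\to\infty}\lambda_{\eta,j}\big(\delta_{\kappa_i}(\mu\circ R_{\kappa_i})|T\big)=\lambda_{\eta,j}\big(\delta_\kappa(\mu\circ R_\kappa)|T\big).\]
\end{lemma}

\begin{proof}
Fix $\alpha\in\QQ$, and put $y=z+\alpha$ and $s=\kappa'-j+1\ne0$. Let $u_\infty=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $u_\alpha\ne1$ be a unipotent element of $\Gamma_1(M)$ fixing $\alpha$, with lower left entry $C$. It acts by $\phi(y)\mapsto(1+Cy)^{\kappa'}\phi(y/(1+Cy))$, and $Cy\in p\Zp[z]$. In terms of Bernoulli polynomials and numbers, put
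\[ Q_\infty=\frac{B_{j+1}(y)}{j+1},\qquad Q_\alpha=\frac{y^{j-1}}{sC}\sum_{l\ge0}\binom slB_l\,(Cy)^l.\]
Since $pB_l\in\Zp$, the series converges in $\Qp\langle z\rangle$, and it is $p$-adically continuous in $s\neq0$. We have
\[(u_\infty-1)Q_\infty=y^j=(u_\alpha-1)Q_\alpha.\]
For $s>0$ this is the identity $B_s(x+1)-B_s(x)=sx^{s-1}$, and the general case follows by continuity.

Hence the functional $\xi\mapsto\xi(u_\alpha)(Q_\alpha)-\xi(u_\infty)(Q_\infty)$ on $1$-cocycles kills coboundaries. On the cocycle $u\mapsto\Phi\{u^{-1}\infty,\infty\}$ attached to a symbol $\Phi$, it takes the value $\Phi\{\infty,\alpha\}(y^j)$. Summing with the weights $c_\alpha/j!$ gives the required functional. If $\kappa'>j$, both $Q_\infty$ and $Q_\alpha$ are polynomials of degree $\le\kappa'$, so it factors through $V_{k'}$.

Finally, $\lambda_{\eta,j}(\delta_{\kappa'}(\mu\circ R_{\kappa'})|T)$ is the value of $\mu\circ R_{\kappa'}$ on a finite linear combination of translates of the functions $Q_\infty$ and $Q_\alpha$. The matrices which occur are independent of $\kappa'$, and the coefficients depend on $\kappa'$ only through $\ell_0^{\kappa'}$. The limit formula follows, because $\phi^{\kappa_i-\kappa}\to1$ in the Gauss norm for every $\phi\in\Zp^\times+p\Zp\langle z\rangle$.
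\end{proof}

The operator $R_\kappa$ will appear as the smoothing factor of Kato's classes. It is not invertible, and the next lemma allows us to divide by it nonetheless.

\begin{lemma}\label{lem:divide}
Let $\xi\in H^1(Y(\CC),\cD_\kappa)$ and $h\ge v_p(M)$. If $c$ is close enough to $1$ in $\Zp$, there is $\mu\in A_h^*$ such that $\delta_\kappa(\mu\circ R_\kappa)$ is the image of $\xi$ in $H^1(Y(\CC),\bD_\kappa)$.
\end{lemma}

\begin{proof}
Put $a=j-1$ and $b=\kappa-a$. Since $j\ge k+1$, we have $a\ge2$ and $b\le-2$. Let $\Delta=(u\partial_u-a)(v\partial_v-a)$, and let $\mathcal N$ be its kernel on $A_{h+1}$. On each disc of radius $p^{-h-1}$, an element of $\mathcal N$ is a linear combination of $u^av^b$ and $u^bv^a$. In particular $\mathcal N$ is finite-dimensional.

We claim that $1+\rho+\rho^2$ is injective on $\mathcal N$. Suppose that it kills $\phi$, and that $\phi=A_1u^av^b+B_1u^bv^a$ near a point with $uv(u-v)\ne0$. We obtain an identity of rational functions
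\begin{multline*}
A_1u^av^b+B_1u^bv^a+A_2(v-u)^au^b+B_2(v-u)^bu^a\\+A_3v^a(u-v)^b+B_3v^b(u-v)^a=0.
\end{multline*}
As $b\le-2$, the polar part along $v=0$ shows that $A_1u^a+B_3(u-v)^a$ is divisible by $v^2$. As $a\ne0$, this forces $B_3=A_1=0$. The polar part along $u=0$ likewise gives $B_1=0$. Such points are dense, so $\phi=0$.

Write $\xi=\delta_\kappa(\nu)$ with $\nu$ locally analytic. By the claim, there is a locally analytic distribution $\nu'$ such that $\nu'\circ(1+\rho+\rho^2)$ agrees with $\nu$ on $\mathcal N$. By \eqref{eq:manin}, we may therefore assume that $\nu$ kills $\mathcal N$.

Next we construct a continuous map $I:A_h\to A_{h+1}$ with $\Delta I\Delta=\Delta$. Consider a closed disc of radius $p^{-h-1}$, with coordinate $u$ say, and the concentric open disc $U$ of radius $p^{-h}$. On $U$ we have $\Delta=-(u\partial_u-a)(u\partial_u-b)$. If $0\notin U$, each factor $u\partial_u-l=u^{l+1}\partial_uu^{-l}$ has a continuous right inverse on $\mathcal O(U)$, given by integration, and hence so does $\Delta$. If $0\in U$, we send $u^l$ to $-u^l/((l-a)(l-b))$ for $l\ne a$, and $u^a$ to $0$; this is also continuous on $\mathcal O(U)$. Restricting to the closed discs gives $I$.

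For $\phi\in A_h$ we have $I\Delta\phi-\phi\in\mathcal N$, so $\nu=\nu\circ I\Delta$ on $A_h$. The operators $u\partial_u$ and $v\partial_v$ are bounded on $A_h$. So for $c$ close to $1$, the exponential series gives
\[ R_\kappa=c^4(1-c^{a-u\partial_u})(1-c^{a-v\partial_v})=J\Delta\]
with $J$ an automorphism of $A_h$. We take $\mu=\nu\circ IJ^{-1}$.
\end{proof}

\subsection{Beilinson--Kato classes}

For each $w$ and each $s\ge n$, the curve $Y(Mp^s)_{\Qp}$ is a finite \'etale cover of $Y_K$, by means of the Weil pairing and the map $(E,e_1,e_2)\mapsto(E,p^s(w_1e_1+w_2e_2))$. Let $\cB_w$ be a geometric fibre of this tower, and $\cB$ the disjoint union of the $\cB_w$. A point of $\cB_w$ gives a basis $(e_1,e_2)$ of $\TT$ such that $ue_1+ve_2\in\TT_P$ for all $(u,v)\in\cP_w$.

The elements ${}_{c,c}z_{Mp^s,Mp^s}\in K_2(Y(Mp^s))$ are norm-compatible \cite[Proposition 2.3]{Kato}. Their Chern classes therefore define an element of $H^2(\pi_1(Y_K),\Zp[[\cB]](2))$. If $\psi$ is a continuous equivariant map from $\cB$ to a Banach representation $U$, we write $\int\psi\in H^2(\pi_1(Y_K),U(2))$ for the image of this element. The same notation applies after restriction to the fundamental group of an affinoid in $Y_K^{\an}$. For $\mu\in A_h^*$ and $\kappa'\ge0$, put
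\[ y_{\kappa'}(\mu)=\int\mu\big((ue_1+ve_2)^{\kappa'}\big)\otimes\langle e_1,e_2\rangle^{-j-1}\ \in\ H^2\big(Y_K,\Sym^{\kappa'}\TT\otimes\Qp(1-j)\big),\]
where on $\cB_w$ we use the restriction of $\mu$ to $\cP_w$. We also write $y_{\kappa'}(\mu)$ for its image in $H^1(K,V_{k'}(k'-1-j))$. Our conventions for Poincar\'e duality differ from Kato's at most by a sign depending on the parity of the weight. All our weights have the same parity, and we absorb this sign into $\int$.

\begin{proposition}\label{prop:BK}
We have $Z_{\eta,j}(y_{\kappa'}(\mu))|\se=Z_{\eta,j}(\bz_\gamma)$, where $\gamma=\delta_{\kappa'}(\mu\circ R_{\kappa'})|\se\in V^0_{k'}$.
\end{proposition}

\begin{proof}
We follow \cite[Lemma 13.10]{Kato}. Fix $w$ and $0\le l\le\kappa'$, and let $\delta\in V_{k'}$ be the class of $I_w\otimes e_1^le_2^{\kappa'-l}$. This is Kato's $\delta_{1,M}(k',l+1,\xi)$ for a suitable $\xi\in\mathrm{SL}_2(\ZZ)$. By \cite[\S\S8.4, 8.9]{Kato}, the integral of $e_1^le_2^{\kappa'-l}\langle e_1,e_2\rangle^{-r}$ over $\cB_w$ is the localization of
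\[{}_{c,c}z^{(p)}_{1,M,p^n}(k',r,l+1,\xi,S),\]
where $S$ is the set of primes dividing $M$. As $n$ and $r$ vary, these classes are the images of $y\otimes\zeta^{\otimes(k'-r)}$ for a single $y\in H^1_{\Iw}(V_{k'})$.

For $r=k'-1$, Kato's reciprocity law and period formula \cite[Theorems 9.6 and 5.6, with Lemma 5.4]{Kato} state that, for every $\eta'$ of $p$-power conductor,
\begin{multline*}
\per\big(Z_{\eta',\kappa'}(y)|\se\big)^\pm\\=\big(c^2-c^{\kappa'+1-l}\eta'(c)^{-1}\big)\big(c^2-c^{l+1}\eta'(c)^{-1}\big)\,(\delta|\se)^\pm|\Lambda(\eta',k'-1),
\end{multline*}
with $\pm=\eta'(-1)$. By the freeness and non-vanishing in Theorem \ref{thm:kato}, an element of $H^1_{\Iw}(V^0_{k'})$ is determined by its images under the maps $Z_{\eta',\kappa'}$. Comparing with \eqref{eq:kato}, we obtain
\[ (y|\se)\otimes\zeta=(c^2-c^{\kappa'+1-l}\sigma_c)(c^2-c^{l+1}\sigma_c)\,(\bz_{\delta|\se}\otimes\zeta).\]
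Twist by $\zeta^{\otimes(\kappa'-j)}$ and pass to $K$, on which $\sigma_c$ is trivial. The factor becomes $(c^2-c^{j+1-l})(c^2-c^{j+1-(\kappa'-l)})$, which is the eigenvalue of $R_{\kappa'}$ on $u^lv^{\kappa'-l}$. Now multiply by $\binom{\kappa'}{l}\mu(u^lv^{\kappa'-l}1_{\cP_w})$ and sum over $l$ and $w$.
\end{proof}

\subsection{Interpolating the dual exponential}

\begin{proposition}\label{prop:interpolate}
Let $U\subset W\cap Y^{\an}$ be an affinoid. There is an $h$ such that, for every $c$ and every $\mu\in A_h^*$, there are sections $G_{\kappa'}\in(\omega^{\kappa'}\otimes\Omega^1)(U_K)$, for $\kappa'\ge0$, with the following properties.
\begin{itemize}
\item[(a)] If $\kappa'\ge j$, then $G_{\kappa'}$ is the restriction of the classical form $\exp^*y_{\kappa'}(\mu)$.
\item[(b)] If $\kappa'<j$, then the class of $G_{\kappa'}$ in $H^1_{\dR}(U_K,\Sym^{\kappa'}\cE)$ is the restriction of $\exp^*y_{\kappa'}(\mu)$.
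\item[(c)] Suppose $U$ contains a small circle around a cusp of $W$. Then on this circle
\[G_{\kappa_i}/(p^s\omega_{\can})^{\kappa_i}\longrightarrow G_\kappa/(p^s\omega_{\can})^\kappa\]
uniformly, where $s$ depends only on the cusp and is $0$ at the cusps $\langle d\rangle\infty$.
\end{itemize}
\end{proposition}

The proof needs two lemmas. We may assume that $U_K$ is connected. Let $\cV$ be a module with connection on $U_K$, with an exhaustive decreasing filtration by vector bundles, which has locally free graded pieces, is Griffiths transversal, and has $\Fil^1\cV=0$. Let $C(\cV)=[C^0\to C^1]$ be the image of the complex
\[\Fil^0(\cV\otimes\OB)\xrightarrow{\ \nabla\ }\Fil^{-1}(\cV\otimes\OB)\otimes\Omega^1\]
in the complex $\cV\otimes(\OB/\Fil^{j+1})\to\cV\otimes(\OB/\Fil^j)\otimes\Omega^1$, on the pro-\'etale site.

The universal finite \'etale cover of $U_K$ is affinoid perfectoid, and these sheaves are acyclic on it \cite[\S\S4, 6]{Sch}. So their cohomology is computed by continuous cochains of $\pi_1(U_K)$ with values in their sections over this cover. The sections of $\OB^+/\Fil^l$ form a Banach algebra. Bounding the power of $t=\log[\zeta]$ in the denominators exhibits the cochain complex as a countable increasing union of complexes of Banach spaces.

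\begin{lemma}\label{lem:cohomology}
Cup product with $\log\chi$ gives an isomorphism, functorial in $U$ and $\cV$,
\[ \coker\Big(\nabla:\Fil^{1-j}\cV(U_K)\to(\Fil^{-j}\cV\otimes\Omega^1)(U_K)\Big)\ \cong\ H^2\big(U_K,C(\cV)(1-j)\big).\]
If $\cV=\Sym^{\kappa'}\cE$ and $y\in H^2(Y_K,\Sym^{\kappa'}\TT\otimes\Qp(1-j))$, then the image of $y$ on the right corresponds to the restriction of $\exp^*y$.
\end{lemma}

\begin{proof}
Filter by the filtration of $\OB$. The graded pieces are
\begin{align*}
\gr^lC^0&=\Fil^{-l}\cV\otimes\gr^l\OB&&(0\le l\le j),\\
\gr^lC^1&=\Fil^{-l-1}\cV\otimes\gr^l\OB\otimes\Omega^1&&(-1\le l\le j-1).
\end{align*}
Let $\mathcal F$ be a vector bundle. By \cite[Proposition 6.16]{Sch} and Tate acyclicity, $\mathcal F\otimes\gr^l\OB(1-j)$ has no cohomology on $U_K$ unless $l=j-1$. In that case its cohomology is $\mathcal F(U_K)$ in degree $0$ and $\mathcal F(U_K)\log\chi$ in degree $1$. The first assertion follows.

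The same calculation applies on $X_K$ to the untruncated logarithmic complex of \cite{DLLZ}. It shows that the image of $y$ in the cohomology of that complex is $\log\chi\cup d$ for some $d\in\Fil^0D_{\dR,K}(V)$, where $V=V_{k'}(k'-1-j)$. Over $\overline K$, the map from $\Sym^{\kappa'}\TT$ to that complex induces the comparison isomorphism. So by the Hochschild--Serre spectral sequence, the image of $y$ in $H^1(K,V\otimes B^+_{\dR})$ is $\log\chi\cup d$. By \cite[Theorem II.1.4.1]{Kato93} this means that $d=\exp^*y$, once the universal sign in the cup product is fixed suitably. Now restrict to $U_K$ and truncate.
\end{proof}

Let $\cV_{\kappa'}=\mathrm{Diff}\otimes\omega^{\kappa'}$ be the induced module over the sheaf of differential operators, with $\Fil^{-l}$ given by the operators of order $\le l$. The maps $\nabla:\gr^{-l}\to\gr^{-l-1}\otimes\Omega^1$ are isomorphisms for $l\ge0$. So for $\cV_{\kappa'}$ the cokernel in Lemma \ref{lem:cohomology} is $(\omega^{\kappa'}\otimes\Omega^1)(U_K)$. There is a natural filtered horizontal map $\cV_{\kappa'}\to\Sym^{\kappa'}\cE$. By Kodaira--Spencer it is an isomorphism on $\Fil^{-l}$ for $l\le\kappa'$.

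\begin{lemma}\label{lem:kernel}
There are $\pi_1(U_K)$-equivariant maps $x\mapsto[x]_{\kappa'}$, from $\TT_P$ to the horizontal sections of $C^0(\cV_{\kappa'})$, such that $[x]_{\kappa'}$ maps to $x^{\kappa'}$ in $C^0(\Sym^{\kappa'}\cE)$. They are locally analytic in $x$, with a radius independent of $\kappa'$.
\end{lemma}

\begin{proof}
Choose locally a basis $\omega_0$ of $\omega$. Let $\partial$ be the derivation for which $\omega_1=\nabla_\partial\omega_0$ satisfies $\langle\omega_0,\omega_1\rangle=1$. Then $\nabla_\partial\omega_1=H\omega_0$ for some function $H$. Define a basis of $\cV_{\kappa'}$ by $v_0=\omega_0^{\kappa'}$ and
\begin{equation}\label{eq:basis}
\nabla_\partial v_l=v_{l+1}+l(\kappa'-l+1)Hv_{l-1}.
\end{equation}
By induction, $v_l$ maps to $l!\binom{\kappa'}l\omega_0^{\kappa'-l}\omega_1^l$ in $\Sym^{\kappa'}\cE$.

Under the relative comparison isomorphism, $x\in\TT$ becomes a horizontal section $x_0\omega_0+x_1\omega_1$, with $x_0\in\OB^+$ and $x_1\in\Fil^1\OB^+$. Thus $\partial x_0=-Hx_1$ and $\partial x_1=-x_0$. Modulo $\Fil^1$, the section $x_0\omega_0$ is the image of $x$ under the Hodge--Tate map. At a geometric point, that map kills a nonzero $x$ only if $E$ is not supersingular and $x$ lies in the Tate module of the formal group \cite[\S III.3]{Sch15}. By the definition of $W$, this never happens for $x\in\TT_P$. So $x_0$ is a unit of $\OB^+/\Fil^{j+1}$, and we may put
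\begin{equation}\label{eq:kernel}
[x]_{\kappa'}=\sum_{l=0}^j\frac{x_0^{\kappa'-l}x_1^l}{l!}\,v_l.
\end{equation}
This lifts $x^{\kappa'}$. We have
\[ \partial\Big(\frac{x_0^{\kappa'-l}x_1^l}{l!}\Big)=-(\kappa'-l)H\frac{x_0^{\kappa'-l-1}x_1^{l+1}}{l!}-\frac{l\,x_0^{\kappa'-l+1}x_1^{l-1}}{l!}.\]
These two terms cancel the multiples of $v_l$ which arise from $\nabla_\partial v_{l+1}$ and $\nabla_\partial v_{l-1}$ in \eqref{eq:basis}. What remains is divisible by $x_1^j$, and so vanishes in $C^1$.

Suppose $\omega_0$ is replaced by $\phi\omega_0$. Then $(x_0,x_1)$ is replaced by $(\phi^{-1}x_0-\phi^{-2}(\partial\phi)x_1,\ \phi x_1)$. Each $v_l$ is replaced by $\phi^{\kappa'}$ times a combination of $v_0,\dots,v_l$ with coefficients polynomial in $\kappa'$. Since $x_1$ is nilpotent, the coordinates of the difference between the two versions of \eqref{eq:kernel} are $x_0^{\kappa'}$ times polynomials in $\kappa'$. These polynomials vanish for $\kappa'\ge j$, where both versions equal $x^{\kappa'}$. So they vanish identically, and the local definitions glue.

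Finally, $x_0$ and $x_1$ are linear in $x$, and $x_0^{-1}$ is bounded on the compact set $\TT_P$. So $x_0^{-1}$ is analytic on balls of a fixed radius, and the same radius serves for all $\kappa'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:interpolate}]
By Lemma \ref{lem:kernel}, for $h$ large we may define
\[ \psi_{\kappa'}(e_1,e_2)=\mu\big([ue_1+ve_2]_{\kappa'}\big)\otimes\langle e_1,e_2\rangle^{-j-1}.\]
Let $G_{\kappa'}$ correspond to $\int\psi_{\kappa'}\in H^2(U_K,C(\cV_{\kappa'})(1-j))$ under Lemma \ref{lem:cohomology}. The map to $C(\Sym^{\kappa'}\cE)$ carries this class to the image of $y_{\kappa'}(\mu)$. If $\kappa'\ge j$ it is an isomorphism of complexes, and Lemma \ref{lem:cohomology} gives (a). If $\kappa'<j$, the cokernel in that lemma for $\Sym^{\kappa'}\cE$ is $H^1_{\dR}$, and we obtain (b).

For (c), we may replace $U$ by the circle and enlarge $K$. Then $E$ is a Tate curve, with an exact sequence $0\to\Zp(1)\to\TT\xrightarrow{\ord}\Zp\to0$. As the cusp lies in $W$, we have $\ord(\TT_P)\subset p^s\Zp^\times$ for some $s<v_p(M)$, and $s=0$ at $\langle d\rangle\infty$. Take $\omega_0=p^s\omega_{\can}$. The periods of the Tate curve give $H=0$ and $x_0=\pm p^{-s}\ord(x)\in\Zp^\times$. So in the basis $(v_l)$ the complex $C(\cV_{\kappa'})$ is independent of $\kappa'$, and
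\[[x]_{\kappa_i}=x_0^{\kappa_i-\kappa}[x]_\kappa.\]
For $x=ue_1+ve_2$, the factor $x_0^{\kappa_i-\kappa}$ tends to $1$ in $A_h$, uniformly in $(e_1,e_2)$. Hence $\psi_{\kappa_i}\to\psi_\kappa$ in the Banach space $\Psi$ of continuous equivariant maps from $\cB$ to the horizontal sections of $C^0(-j-1)$ with coefficients in $\OB^+$.

It remains to see that the linear map $\psi\mapsto G$ is continuous on $\Psi$. Fixing a cocycle for Kato's class, we get a cocycle for $\int\psi$ depending continuously on $\psi$. Consider the triples $(\psi,G,\vartheta)$ such that this cocycle equals $\log\chi\cup G+d\vartheta$, with the cochain $\vartheta$ in the $l$-th complex of Banach spaces. For each large $l$ they form a Banach space, and the projections of these spaces cover $\Psi$. By Baire's theorem and the open mapping theorem, one of the projections is surjective and open. This gives the continuity.
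\end{proof}

\subsection{The reciprocity law}

\begin{theorem}\label{thm:reciprocity}
Let $p$ be any prime, $M\ge5$ a multiple of $p$, $k\ge2$ and $j\ge k+1$. Let $\eta$ be a Dirichlet character of $p$-power modulus. Let $\Phi\in\Symb(\cD_\kappa)|\se$, with classical specialization $\gamma\in V_k^0$. Then $\Theta_{\eta,j}(\Phi)$ is the expansion of a modular form of weight $k$ on $W$, and
\[ \big[\Theta_{\eta,j}(\Phi)\big]=Z_{\eta,j}(\bz_\gamma)\big|_W\qquad\text{in }H_k(W)\otimes\Qpb.\]
The map $\Theta_{\eta,j}$ commutes with the Hecke and diamond operators.
\end{theorem}

\begin{proof}
Write $\Phi=\Phi'|\se$. Let $U_0\subset W$ be a connected affinoid containing $\infty$. Choose an affinoid $U_1\subset W$ containing $U_0$, its image under the correspondence $T_{\ell_0}$, and all cusps of $W$. Let $U$ be the complement in $U_1$ of small open discs around the cusps.

Take $h$ as in Proposition \ref{prop:interpolate}. By Lemma \ref{lem:divide}, we may choose $c$ and $\mu\in A_h^*$ such that $\delta_\kappa(\mu\circ R_\kappa)$ is the class of $\Phi'$. Put $F_{\kappa'}=\sum_b\eta(b)\sigma_bG_{\kappa'}$.

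By Proposition \ref{prop:interpolate}(a), $F_{\kappa_i}$ is the classical form $Z_{\eta,j}(y_{\kappa_i}(\mu))$. Since $j\le\kappa_i$, Propositions \ref{prop:BK} and \ref{prop:critical} give
\begin{equation}\label{eq:high}
F_{\kappa_i}|\se\langle d\rangle=\sum_{m\ge1}\lambda_{\eta,j}\big(\delta_{\kappa_i}(\mu\circ R_{\kappa_i})|\se\langle d\rangle T_m\big)\,q^m.
\end{equation}
By Proposition \ref{prop:interpolate}(c), the Laurent expansion of $F_\kappa$ on each boundary circle is a limit of power series. So $F_\kappa$ extends to a modular form on $U_1$, and $F_\kappa|\se$ is defined on $U_0$. The operator $\se$ acts on expansions by a formula which is continuous in the weight. Letting $i\to\infty$ in \eqref{eq:high} and using Lemma \ref{lem:extend}, we find that near $\infty$
\begin{equation}\label{eq:limit}
F_\kappa|\se\langle d\rangle=\Theta_{\eta,j}(\Phi|\langle d\rangle).
\end{equation}

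By Proposition \ref{prop:interpolate}(b), $F_\kappa$ represents $Z_{\eta,j}(y_\kappa(\mu))$ on $U$. The same then holds in the logarithmic cohomology of $U_1$. Indeed, near a cusp $\nabla$ has a constant nilpotent matrix with respect to $dq/q$, so a primitive of a logarithmic form has no negative Laurent coefficients. Applying $\se$ and Proposition \ref{prop:BK}, now in weight $k$, we see that $F_\kappa|\se$ represents $Z_{\eta,j}(\bz_\gamma)$ on $U_0$.

Now let $U_0$ increase to $W$. By \eqref{eq:limit} the forms $F_\kappa|\se$ all have expansion $\Theta_{\eta,j}(\Phi)$, so they glue. The equality of classes also passes to $W$, since the primitives on the various $U_0$ form torsors under finite-dimensional spaces and can therefore be chosen compatibly. Equivariance for the diamond operators is \eqref{eq:limit}. Equivariance for the $T_m$ then follows from their action on expansions.
\end{proof}

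Let $g$ be a cuspidal newform of level $N$, let $f=\bar g$, and take $M=Np^3$. The combination of degeneracy maps which sends $g$ to $\sum_{p\nmid m}a_m(g)q^m$ embeds $V(f)$ in $V_k^0$, and embeds $D_{\dR}(V(f))$ in the kernel of $U_p$ on $D_k$.

\begin{corollary}\label{cor:all}
Let $p$ be any prime and $g$ any cuspidal newform of weight $k\ge2$. Let $\gamma\in V(f)$, and let $\Phi\in\Symb(\cD_\kappa)|\se$ be any lift of its image in $V_k^0$. For every $\eta$ and every $j\ge k+1$, the class $Z_{\eta,j}(\bz_\gamma^{\Kato})$ is the unique element of $D_{\dR}(V(f))\otimes\Qpb$ whose restriction to $W$ is
\[ \prod_{\ell\mid N,\ \ell\ne p}P_\ell\big(g,\eta(\ell)\ell^{-j-1}\big)^{-1}\cdot\big[\Theta_{\eta,j}(\Phi)\big].\]
\end{corollary}

\begin{proof}
Lifts exist by Lemma \ref{lem:lift}. The Euler factors are nonzero, since $j+1$ is in the region of absolute convergence. The formula is Theorem \ref{thm:reciprocity}, and uniqueness is Lemma \ref{lem:injective}.
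\end{proof}

\begin{note}
Up to elementary factors, the classes $Z_{\eta,j}(\bz^{\Kato}_\gamma)$ are the values interpolated by the $p$-adic $L$-function of \cite{RJ}. The corollary thus computes that function from modular symbols, even when $g$ is supercuspidal at $p$. Proposition \ref{prop:critical} gives the same formula for $0\le j\le k-2$. Our argument does not treat $j=k-1$ and $j=k$ directly. For odd $p\nmid N$, all characters are covered by the next section.
\end{note}

\section{Equality of $p$-adic $L$-functions}

Suppose now that $p$ is odd and prime to $N$. Let $\alpha,\beta$ be the roots of the Hecke polynomial of $g$ at $p$. Take $M=Np^2$, and this time embed $V(f)$ in $V_k^0$ by the degeneracy map which preserves expansions. Put $D=D_{\mathrm{cris}}(V(f)(k-1))$, on which $\varphi$ has eigenvalues $\alpha^{-1}$ and $\beta^{-1}$.

As in \cite[\S3]{LLZ}, let $L_p^{\Kato}(\gamma)\in\cH(\Gamma)\otimes D$ be the image of $\bz_\gamma^{\Kato}\otimes\zeta^{\otimes(k-1)}$ under Perrin-Riou's regulator. Its interpolation formula \cite[Appendix B]{LZ} gives, for $j\ge k+1$,
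\begin{equation}\label{eq:PR}
L_p^{\Kato}(\gamma)(\chi^j)=j!\,(1-p^j\varphi)(1-p^{-j-1}\varphi^{-1})^{-1}Z_{1,j}(\bz_\gamma^{\Kato}).
\end{equation}

Let $M_k^\dagger$ be the space of overconvergent forms of tame level $N$, and put $H^\dagger=M_k^\dagger/\theta^{k-1}M^\dagger_{2-k}$. We use the following facts from \cite[\S\S4--7]{Col}. The space $H^\dagger$ is the overconvergent logarithmic de Rham cohomology of $\Sym^\kappa\cE$ on the ordinary locus of level $N$. Restriction embeds $D$ in $H^\dagger$, and $U_p$ acts on $D$ as $\varphi^{-1}$. The quotient of $H^\dagger$ by the parabolic cohomology of level $N$ contains only Eisenstein and $p$-new systems of eigenvalues.

Let $\mathfrak T$ be the algebra generated by $U_p$, the diamond operators and the $T_\ell$ with $\ell\nmid Np$. Let $\bS_\beta$ be the generalized $\mathfrak T$-eigenspace of the $p$-stabilization $g_\beta$ in the $\cD_\kappa$-valued symbols of level $\Gamma_1(N)\cap\Gamma_0(p)$, and let $M^\dagger_\beta$ be its generalized eigenspace in $M_k^\dagger$. Both are finite-dimensional. Specialization is surjective on finite slope parts \cite[\S5]{PS}, so every $\gamma\in V(f)$ lifts to $\bS_\alpha+\bS_\beta$.

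\begin{theorem}\label{thm:vector}
The series $\Theta(\Phi)=\sum_{m\ge1}L_p(\Phi|T_m)q^m$ defines a $\mathfrak T$-linear map $\bS_\beta\to\cH(\Gamma)\otimes M^\dagger_\beta$, and likewise for $\alpha$. If $\Phi\in\bS_\alpha+\bS_\beta$ is any lift of $\gamma\in V(f)$, then
\[ L_p^{\Kato}(\gamma)=[\Theta(\Phi)]\qquad\text{in }\cH(\Gamma)\otimes H^\dagger.\]
\end{theorem}

\begin{proof}
The operators $\se$ and $U_p$ are invertible on $\bS_\alpha+\bS_\beta$. So is $\mathsf P_j=\prod_{\ell\mid M}(1-\ell^{-j-1}U_\ell)$ for all large $j$. For any symbol $\Phi$ we have $(\Phi|U_p)\{\infty,0\}(z^j1_{p\Zp})=p^j\Phi\{\infty,0\}(z^j)$. Together with \eqref{eq:trivial}, this gives
\[ \Theta(\Phi)(\chi^j)=j!\,\Theta_{1,j}\big(\Phi\,|\,(1-p^jU_p^{-1})\mathsf P_j^{-1}\big).\]

By Theorem \ref{thm:reciprocity} this is a form on $W$, it depends $\mathfrak T$-linearly on $\Phi$, and it is fixed by $\langle d\rangle$ for $d\equiv1\bmod N$. Now $W$ contains a strict neighbourhood of the component of the ordinary locus through $\infty$. That component is the Igusa cover of the ordinary locus of level $N$, with these $\langle d\rangle$ as Galois group. So the form descends to an element of $M_k^\dagger$, and pullback of de Rham classes to the cover is injective.

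For $\ell\mid N$, the operator $U_\ell$ acts on the image of $V(f)$ by $a_\ell(g)$. Hence the factors of $\mathsf P_j$ at these primes cancel the Euler factors in the definition of $\bz_\gamma$. If $\Phi$ lifts $\gamma$, Theorem \ref{thm:reciprocity} therefore gives
\[ [\Theta(\Phi)(\chi^j)]=j!\,(1-p^jU_p^{-1})(1-p^{-j-1}U_p)^{-1}Z_{1,j}(\bz^{\Kato}_\gamma)\]
in $H^\dagger$. Since $U_p=\varphi^{-1}$ on $D$, this is $L_p^{\Kato}(\gamma)(\chi^j)$ by \eqref{eq:PR}.

The symbols $\Phi|T_m$ span a finite-dimensional space, so $\Theta(\Phi)$ lies in the tensor product of $\cH(\Gamma)$ with a finite-dimensional space of $q$-series. An element of $\cH(\Gamma)$ which vanishes at $\chi^j$ for all large $j$ is zero. So all the assertions follow from their validity at these characters.
\end{proof}

Assume that $\alpha\ne\beta$, as is automatic in critical slope. Choose a basis $\mathbf d$ of $D^{\varphi=\beta^{-1}}$, and let $L^{\Kato}_{p,\beta}(\gamma)\cdot\mathbf d$ be the component of $L_p^{\Kato}(\gamma)$ in this eigenspace. By the facts recalled above, $\mathbf d$ spans the generalized eigenspace of $g_\beta$ in $H^\dagger$. So there is a nonzero functional $w$ on $M^\dagger_\beta$ with
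\[[F]=w(F)\,\mathbf d.\]

We also need Bella\"iche's structure theorem \cite[Theorems 2.16, 3.30 and 4.7]{Bel}. It states that $M^\dagger_\beta$, $\bS_\beta^+$ and $\bS^-_\beta$ are free of rank one over the same quotient $\mathcal R\cong\Qpb[x]/(x^e)$ of $\mathfrak T$, where $e$ is the ramification index of the eigencurve over weight space at $g_\beta$. Its hypothesis that $g_\beta$ be decent is verified in \cite{Bel} for CM forms. For the other cusp forms it follows from the vanishing of the adjoint Selmer group \cite{NT}.

Let $\mathfrak m$ be the maximal ideal of $\mathcal R$. Every nonzero submodule of $M_\beta^\dagger$ contains $g_\beta$, and $a_1(g_\beta)=1$. So the pairing $(T,F)\mapsto a_1(F|T)$ on $\mathcal R\times M^\dagger_\beta$ is perfect.

\begin{definition}
Let $\mathsf t\in\mathcal R$ be the unique element with $a_1(F|\mathsf t)=w(F)$ for all $F\in M_\beta^\dagger$. For $\gamma\in V(f)$, choose a lift $\Phi_\alpha+\Phi_\beta\in\bS_\alpha\oplus\bS_\beta$ and put
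\[\Phi_\gamma^{\can}=\Phi_\beta|\mathsf t.\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $g$ be a cuspidal newform of weight $k\ge2$ and level prime to the odd prime $p$, and let $\beta$ be a simple root of its Hecke polynomial, of any slope. Then $\gamma\mapsto\Phi^{\can}_\gamma$ is independent of the choice of lifts, and is an isomorphism from $V(f)$ onto the space of overconvergent eigensymbols for $g_\beta$, respecting signs. For every $\gamma$ we have
\[ L^{\Kato}_{p,\beta}(\gamma)=L_p(\Phi_\gamma^{\can})\qquad\text{in }\cH(\Gamma).\]
\end{theorem}

\begin{proof}
The functional $w$ is nonzero and kills $\mathfrak mM^\dagger_\beta$, so $\mathsf t$ spans the annihilator of $\mathfrak m$ in $\mathcal R$. Thus $\mathsf t$ induces an isomorphism from $\bS_\beta^\pm/\mathfrak m\bS^\pm_\beta$ to the eigenspace $\bS^\pm_\beta[\mathfrak m]$. Specialization identifies the first of these with the classical eigenspace of $g_\beta$ of sign $\pm$, onto which $V(f)^\pm$ projects isomorphically. This proves the first assertion. By Theorem \ref{thm:vector},
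\[ L_p(\Phi_\beta|\mathsf t)=a_1\big(\Theta(\Phi_\beta|\mathsf t)\big)=a_1\big(\Theta(\Phi_\beta)|\mathsf t\big)=w\big(\Theta(\Phi_\beta)\big)=L^{\Kato}_{p,\beta}(\gamma).\qedhere\]
\end{proof}

\begin{note}
The element $\Phi^{\can}_\gamma\otimes\mathbf d$ depends only on $\gamma$. If $e=1$ and $\mathbf d$ is the projection of $[g]$, then $\mathsf t=1-\alpha/\beta$ and $\Phi_\gamma^{\can}$ lifts the usual $p$-stabilization of $\gamma$; so we recover the theorems of Kato and Hansen. If $e=2$, choose a nonzero $F\in M^\dagger_\beta$ with $a_1(F)=0$, and an $m$ with $a_m(F)\ne0$. Then
\[ \Phi^{\can}_\gamma\otimes\mathbf d=\frac{\Phi_\beta|(T_m-a_m(g_\beta))}{a_m(F)}\otimes[F].\]
\end{note}

\begin{note}
If $\gamma^+$ and $\gamma^-$ are nonzero, then $L_p(\Phi^{\can}_\gamma)$ is Bella\"iche's $p$-adic L-function with both of its scalars fixed. For $g$ of CM type and $\beta$ the non-unit root, Theorem \ref{thm:main} therefore gives \cite[Theorem 3.4]{LLZ} with both scalars equal to $1$. Consequently the expression for Kato's function in terms of Katz's $p$-adic $L$-function in \cite[Theorem 3.2]{LLZ} holds exactly for $L_p(\Phi^{\can}_\gamma)\otimes\mathbf d$.
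\end{note}

\end{document}
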